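\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{An arithmetic obstruction to Siegel domains\\ of area-preserving H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\maketitle

\begin{abstract}
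We prove that if the area-preserving H\'enon map $(x,y)\mapsto(x^2+c\mp y,\,x)$ is formally linearizable at a periodic point, of any period, then $4c$ is an algebraic integer. For every other complex parameter there are no Siegel domains, and for every other real parameter each irrationally elliptic cycle has a nonzero twist coefficient. The proof shows that over the $p$-adic numbers, $p=2$ included, no saddle of these maps is linearizable. The parameters for which $4c$ is an algebraic integer are not settled here.

\vspace{2mm}
2020 Mathematics Subject Classification: 37F80, 37J40, 37P20;

\vspace{2mm}
Keywords: H\'enon maps, Siegel domains, Birkhoff normal form, twist, non-archimedean dynamics.
\end{abstract}

\tableofcontents

\section{Introduction}

Every bounded Fatou component of a volume-preserving H\'enon map of $\C^2$ is a rotation domain \cite{FM,BS} (see the survey \cite{Bedford-survey}). When the Jacobian is a typical point of the unit circle, Siegel's theorem produces such domains around fixed points; for rotation domains without fixed points, see R.~Krikorian \cite{Krikorian}. The classical case of Jacobian $\pm1$, which goes back to M.~H\'enon \cite{Henon}, is much less clear. There the multipliers of every cycle are in resonance, and a cycle is linearizable only if all of its infinitely many Birkhoff twist coefficients vanish. E.~Bedford asked whether a real area-preserving H\'enon map can have a bounded Fatou component that meets the real plane \cite[Question 2]{Bedford}. The first candidate for such a component is an elliptic island that has no twist at any order.

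For cycles of small period the first twist coefficients can be computed. This was done for fixed points by J.~Moser \cite{Moser94} and by H.~Dullin, J.~Meiss and D.~Sterling \cite{DMS}; see \cite{DGG} for period two. Already in these cases the first coefficient vanishes at certain parameters. A given map, however, has infinitely many cycles, and one cannot go through them one at a time. Can some cycle of a quadratic area-preserving H\'enon map be linearizable? We show that this is impossible, for all periods at once, unless the parameter satisfies an explicit integrality condition. Our answer is thus a partial one: it leaves out the integral parameters, and it says nothing about rotation domains that contain no periodic point (see Section \ref{sec:conclusion}).

Formal linearizability is an algebraic property, so it may be tested over any completion of the field of definition. Proving complex statements $p$-adically is a familiar device in dimension one (see \cite{Epstein}, which extends an argument of A.~Gleason). At a prime where the parameter is not integral the map becomes a horseshoe, as in the work of K.~Allen, D.~DeMark and C.~Petsche \cite{ADP} (see also \cite{Ingram}). Every cycle is then a saddle, surrounded by invariant curves like those of \cite{Moser56}. One would like to compute a twist coefficient perturbatively, as in the anti-integrable limit of \cite{AA}, but two difficulties arise. First, each coefficient is a sum over the cycle, and it may cancel to high order when $p$ divides the period. Second, in characteristic two the map $(x,y)\mapsto(\tau x+x^2+y,\,x)$ is additive and, for transcendental $\tau$, it really is linearizable. We therefore do not compute any single coefficient. Instead we continue the family of invariant curves, along a finite cover when necessary, until the nonlinearity reaches unit size, and we obtain the contradiction there.

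\section{The model and main results}

\subsection{The model}

Let $c$ belong to an algebraically closed field of characteristic zero, and let $\delta\in\{1,-1\}$. Define
\begin{align*}
f(x,y)=f_{c,\delta}(x,y)=(x^2+c-\delta y,\;x).
\end{align*}
The Jacobian of $f$ is $\delta$. Every quadratic polynomial automorphism of $\C^2$ with positive entropy and Jacobian $\pm1$ is conjugate to one of these maps \cite{FM}. Orbits of $f$ are sequences of points $(x_n,x_{n-1})$ with
\begin{align}\label{eq:rec}
x_{n+1}+\delta x_{n-1}=x_n^2+c.
\end{align}

A point $P$ with $f^k(P)=P$ is \textit{formally linearizable} if there are a linear map $L$ and a pair $\Psi$ of formal power series in two variables, with $\Psi(0)=P$ and $D\Psi(0)$ invertible, such that
\begin{align*}
f^k\circ\Psi=\Psi\circ L.
\end{align*}
The eigenvalues of $Df^k(P)$ are the \textit{multipliers} of $P$.

Over $\C$, we write $K^\pm$ for the sets of points with bounded forward, respectively backward, orbit, and $J=\partial K^+\cap\partial K^-$ for the Julia set. By a \textit{Siegel domain} we mean a component of the interior of $K^+$ that contains a periodic point. For a prime $p$, we write $\C_p$ for the completion of an algebraic closure of $\Q_p$, with $|p|=1/p$. Its group of absolute values is $p^{\Q}$.

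\subsection{Main results}

\begin{thm}\label{thm:main}
Let $c\in\C$ and $\delta=\pm1$. If $f_{c,\delta}$ has a formally linearizable periodic point, then $4c$ is an algebraic integer, and the multipliers of that point are algebraic units.
\end{thm}

\begin{rem}
There is no restriction on the period, on the type of the cycle, or on the height of $c$. In particular, no cycle is linearizable when $c$ is a rational number outside $\frac14\Z$. This includes H\'enon's example $\cos\alpha=0.24$ from \cite{Henon}, for which $\delta=1$ and $c=264/625$.
\end{rem}

Theorem \ref{thm:main} is deduced from its non-archimedean counterpart.

\begin{thm}\label{thm:padic}
Let $p$ be any prime, let $\delta=\pm1$, and let $c\in\C_p$ satisfy $|4c|>1$. Then no periodic point of $f_{c,\delta}$ in $\C_p^2$ is formally linearizable.
\end{thm}

\begin{rem}
If $|4c|\leq1$, then all multipliers have absolute value one (Lemma \ref{lem:cycle}). So the theorem says that no $p$-adic saddle of any map $f_{c,\delta}$ is linearizable.
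\end{rem}

The next theorem records the consequences for complex and real dynamics. Suppose that $c$ is real and that $P\in\R^2$ has multipliers $e^{\pm2\pi i\omega}$, with $\omega$ irrational. The Birkhoff normal form of $f^k$ at $P$ is the formal map
\begin{align*}
z\mapsto z\exp 2\pi i\left(\omega+\omega_1|z|^2+\omega_2|z|^4+\cdots\right),
\end{align*}
and the numbers $\omega_j$ are the \textit{twist coefficients} of $P$ (see \cite[\S 23]{SM}).

\begin{thm}\label{thm:dyn}
Suppose that $4c\in\C$ is not an algebraic integer. Then:
\begin{enumerate}[i.]
\item every periodic point of $f_{c,\delta}$ belongs to $J$, so there are no Siegel domains;
\item if $c$ is real, then every irrationally elliptic periodic point in $\R^2$ has a nonzero twist coefficient. Each neighborhood of such a point contains other periodic points, and contains closed curves around it that are invariant under $f^k$.
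\end{enumerate}
\end{thm}

\begin{rem}
The nonzero coefficient in \textit{ii} need not be the first one. For $\delta=1$ and $c=-9/16$, the fixed point $(-\frac14,-\frac14)$ has $\omega_1=0$ \cite{Moser94,DMS}.
\end{rem}

\section{Proof of main results}

Let $P=(\xi_0,\xi_{-1})$, where $(\xi_n)$ is a $k$-periodic solution of \eqref{eq:rec}. A linearization of $f^k$ also linearizes $f^{2k}$, so we take $k$ even. The multipliers are then $\lambda$ and $\lambda^{-1}$ for some $\lambda$. Put $\tau_n=2\xi_n$. By \eqref{eq:rec},
\begin{align}\label{eq:tau}
\tau_n^2+4c=2\tau_{n+1}+2\delta\tau_{n-1},
\end{align}
and $Df^k(P)$ is the transfer matrix, over one period, of the recurrence
\begin{align}\label{eq:lin}
X_{n+1}+\delta X_{n-1}=\tau_nX_n.
\end{align}
We start with an elementary description of $p$-adic cycles (compare \cite{ADP,Ingram}).

\begin{lem}\label{lem:cycle}
Let the ground field be $\C_p$. If $|4c|\leq1$, then $|\tau_n|\leq1$ for all $n$, and $|\lambda|=1$. If $\Lambda:=|4c|^{1/2}>1$, then the following hold.
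\begin{enumerate}[i.]
\item For all $n$, $|\tau_n|=\Lambda$ and $|\tau_n^2/\tau_0^2-1|<|2|$. If $p=2$, then $|\tau_n/\tau_0-1|\leq2^{-1/2}$.
\item The multipliers can be labeled so that $|\lambda|=\Lambda^k$. A nonzero solution of \eqref{eq:lin} with $X_{n+k}=\lambda^{\pm1}X_n$ satisfies $|X_{n+1}|=\Lambda^{\pm1}|X_n|\neq0$ for all $n$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:cycle}]
Let $M=\max|\tau_n|$. By \eqref{eq:tau}, $M^2\leq\max(|4c|,M)$, so $M\leq\max(|4c|^{1/2},1)$. If $|4c|\leq1$, it follows that $|\lambda+\lambda^{-1}|\leq1$, and so $|\lambda|=1$.

If $\Lambda>1$, then \eqref{eq:tau} gives $|\tau_n^2+4c|\leq|2|\Lambda$. This proves the first two assertions of \textit{i}. For the third, note that $|x-1|>|2|$ implies $|x^2-1|=|x-1|^2$.

Each map $x\mapsto\tau_n-\delta/x$ sends the sphere $|x|=\Lambda$ into itself and contracts it by the factor $\Lambda^{-2}$. So this sphere contains $k$-periodic sequences with $x_n=\tau_n-\delta/x_{n-1}$ and $x'_n=\tau_n-\delta/x'_{n+1}$. The rules $X_{n+1}=x_nX_n$ and $\delta X_{n-1}=x_n'X_n$ define two solutions of \eqref{eq:lin}. They give eigenvectors of $Df^k(P)$ whose eigenvalues have absolute values $\Lambda^{k}$ and $\Lambda^{-k}$. This proves \textit{ii}.
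\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Here we assume Theorem \ref{thm:padic}. If $x\in\C$ is not an algebraic integer, then for some prime $p$ there is an embedding $\iota:\Q(x)\to\C_p$ with $|\iota(x)|>1$. The fields $\C$ and $\C_p$ are algebraically closed and both have transcendence degree $2^{\aleph_0}$ over $\Q$, so $\iota$ extends to an isomorphism $\C\to\C_p$.

Suppose that $4c$ is not an algebraic integer, and take $x=4c$. Applying $\iota$ to the coefficients of $f$, $\Psi$ and $L$, we contradict Theorem \ref{thm:padic}. So $4c$ is an algebraic integer. By Lemma \ref{lem:cycle}, $|\iota(\tau_n)|\leq1$ for every $p$ and every isomorphism $\iota:\C\to\C_p$. Hence the $\tau_n$ are algebraic integers. So is the trace $\lambda+\lambda^{-1}$, and therefore $\lambda$ is a unit. \qed

\subsection{Proof of Theorem \ref{thm:padic}}

Throughout this section $\Lambda=|4c|^{1/2}>1$, and we assume, for a contradiction, that $P$ is formally linearizable.

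\subsubsection{Equations for invariant curves}

We look for Laurent series $y_n(t)=\sum_{j\in\Z}a_{n,j}t^j$ and factors $\mu_n$, indexed by $n\in\Z/k\Z$, such that
\begin{align}\label{eq:curve}
y_{n+1}(\mu_nt)+\delta y_{n-1}(t/\mu_{n-1})=\tau_ny_n(t)+y_n(t)^2.
\end{align}
This says that $f$ maps the curve $t\mapsto(\xi_n+y_n(t),\,\xi_{n-1}+y_{n-1}(t/\mu_{n-1}))$ to the next such curve, and multiplies the parameter by $\mu_n$. We use a variable $s$ and auxiliary unknowns $\nu_n$ to normalize the three central coefficients:
\begin{align}\label{eq:central}
\begin{gathered}
a_{n,1}=s,\qquad a_{n,0}=z_n,\qquad a_{n,-1}=b_n,\\
b_0=s,\qquad b_n=\delta\mu_{n-1}b_{n-1}/\nu_n\quad(1\leq n\leq k-1).
\end{gathered}
\end{align}
Write $Q_{n,j}=\sum_{l\in\Z}a_{n,l}a_{n,j-l}$. The coefficients of $t^j$ in \eqref{eq:curve}, for $j\neq0$, lead to the system
\begin{align}\label{eq:system}
\begin{aligned}
\mu_n&=\tau_n-\delta/\mu_{n-1}+Q_{n,1}/s&&(j=1),\\
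\nu_n&=\tau_n-\delta/\nu_{n+1}+Q_{n,-1}/b_n&&(j=-1),\\
a_{n+1,j}&=\mu_n^{-j}\left(\tau_na_{n,j}-\delta\mu_{n-1}^{-j}a_{n-1,j}+Q_{n,j}\right)&&(j\geq2),\\
a_{n-1,j}&=\delta\mu_{n-1}^{j}\left(\tau_na_{n,j}-\mu_n^{j}a_{n+1,j}+Q_{n,j}\right)&&(j\leq-2).
\end{aligned}
\end{align}
The constant term gives
\begin{align}\label{eq:zero}
F_n:=z_n^2+\tau_nz_n-z_{n+1}-\delta z_{n-1}+2\sum_{l\geq1}a_{n,l}a_{n,-l}=0.
\end{align}
Linearizability will enter only through the identities
\begin{align}\label{eq:product}
\prod_{n\in\Z/k\Z}\mu_n=\prod_{n\in\Z/k\Z}\nu_n=\lambda.
\end{align}

\begin{lem}\label{lem:formal}
Equations \eqref{eq:central}--\eqref{eq:product} have a solution $(\widetilde\mu_n,\widetilde\nu_n,\widetilde a_{n,j})$ in $\C_p[[s]]$ such that $|\widetilde\mu_n(0)|=|\widetilde\nu_n(0)|=\Lambda$, $s^{|j|}$ divides $\widetilde a_{n,j}$, and $s^2$ divides $\widetilde z_n$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:formal}]
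We may take $L(u,v)=(\lambda u,v/\lambda)$. For $n\in\Z$, let $\xi_n+Y_n(u,v)$ be the first coordinate of $f^n\circ\Psi$. Then
\begin{align*}
Y_{n+1}+\delta Y_{n-1}=\tau_nY_n+Y_n^2,\qquad Y_{n+k}=Y_n\circ L.
\end{align*}
Collect the monomials $u^iv^l$ of $Y_n$ with $i-l=1$ into $uA_n(uv)$, and those with $i-l=-1$ into $vB_n(uv)$. Then $A_{n+k}=\lambda A_n$ and $B_{n+k}=\lambda^{-1}B_n$. The sequences $A_n(0)$ and $B_n(0)$ solve \eqref{eq:lin}, and they are nonzero because $D\Psi(0)$ is invertible. By Lemma \ref{lem:cycle}-\textit{ii}, all $A_n$ and $B_n$ are invertible series.

Let $\chi\in s^2\C_p[[s]]$ solve $\chi A_0(\chi)B_0(\chi)=s^2$, and evaluate all $A_n$ and $B_n$ at $\chi$. Put
\begin{align*}
y_n(t)=Y_n\left(\frac{st}{A_n},\frac{\chi A_n}{st}\right),\qquad
\mu_n=\frac{A_{n+1}}{A_n},\qquad\nu_n=\frac{\delta B_{n-1}}{B_n}.
\end{align*}
These are $k$-periodic in $n$, and they satisfy \eqref{eq:curve} and \eqref{eq:product}. We have $a_{n,1}=s$ and $b_n=\chi A_nB_n/s$. Hence $b_0=s$, and $\nu_nb_n=\delta\mu_{n-1}b_{n-1}$ for every $n$. Comparing coefficients in \eqref{eq:curve} gives \eqref{eq:system} and \eqref{eq:zero}. The divisibility statements are clear, and the absolute values of the constant terms are given by Lemma \ref{lem:cycle}-\textit{ii}.
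\end{proof}

\subsubsection{Continuation of the formal solution}

We shall continue this solution up to the radius
\begin{align*}
R=\min_{i\geq0}r_i,\qquad r_0=|8|^{-1/2}\Lambda,\qquad r_i=\Lambda^{i+1/2}\,|2|^{-1/2^i}\quad(i\geq1).
\end{align*}
The minimum is attained because $r_i\to\infty$. Fix $r\in p^{\Q}$ with $r<R$. For a nonzero integer $j$, let $\ord j$ be the exponent of $2$ in $j$. Define
\begin{align*}
\rho_i&=\left(r\Lambda^{-i-1/2}\right)^{2^i}\quad(i\geq0),&
N_0&=\Lambda\rho_0,\quad N_i=\max_{0\leq h<i}\rho_h^2\quad(i\geq1),\\
w_j&=N_{\ord j}\,\Lambda^{-|j|/2}\quad(j\neq0),&
\sigma&=\max(\Lambda^{-1},1/2).
\end{align*}
The weight $w_j$ will bound $a_{n,j}$. Note that $w_{\pm1}=r$. Since $\rho_i\to0$, the $N_i$ are bounded and $w_j\to0$ as $|j|\to\infty$. Also,
\begin{align*}
|2|\rho_i=(r/r_i)^{2^i}\quad(i\geq1),\qquad\text{so that}\qquad\eta:=\max_{i\geq1}|2|\rho_i<1.
\end{align*}
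For nonzero integers $l,l'$ with $j=l+l'\neq0$, put
\begin{align*}
\Gamma(l,l')=\frac{w_lw_{l'}}{\Lambda^{|j|}w_j}=\frac{N_{\ord l}\,N_{\ord l'}}{N_{\ord j}}\,\Lambda^{-M},\qquad M=\max(|l|,|l'|,|j|).
\end{align*}
Here and below, bars around the indices $j,l,l'$ denote the ordinary absolute value, while $|2|$, $|4|$ and $|8|$ are $p$-adic.

\begin{lem}\label{lem:weights}
The weights have the following properties.
\begin{enumerate}[i.]
\item If $\ord l<\ord l'=i$, then $|2|\Gamma(l,l')\leq\max(|2|\rho_i,\Lambda^{-1})$. If moreover $M\neq2^i$, then $|2|\Gamma(l,l')\leq\Lambda^{-1}$.
\item If $\ord l=\ord l'$ and $l\neq l'$, then $\Gamma(l,l')\leq\Lambda^{-1}$.
\item $\Gamma(l,l)\leq1$, and $\Gamma(l,l)\to0$ as $|l|\to\infty$.
\item If $|l|\geq2$, then $|8|w_l^2\leq\sigma\Lambda^2$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:weights}]
We have $\rho_{h-1}^2=\Lambda^{2^h}\rho_h$, and hence
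\begin{align}\label{eq:N}
N_i\Lambda^{-2^i}=\max_{1\leq h\leq i}\Lambda^{2^h-2^i}\rho_h\qquad(i\geq1).
\end{align}
In case \textit{i}, $\ord j=\ord l$, so $\Gamma(l,l')=N_i\Lambda^{-M}$ with $M\geq2^i$. Both bounds follow from \eqref{eq:N} and $\eta<1$.

By \eqref{eq:N} and the definition of $N_0$, we have $(N_i\Lambda^{-2^i})^2\leq N_{i+1}$ for every $i\geq0$. If $\ord l=\ord l'=i$, then $\ord j>i$ and $N_{\ord j}\geq N_{i+1}$. Therefore $\Gamma(l,l')\leq\Lambda^{2^{i+1}-M}$. If $l\neq l'$, then $|l|\neq|l'|$, so $M\geq3\cdot2^i$. If $l=l'$, then $M=2|l|\geq2^{i+1}$. This gives \textit{ii} and the first part of \textit{iii}. The second part holds because the $N_i$ are bounded above and away from zero.

For \textit{iv}, note that $\sigma\Lambda^2\geq1$. If $l$ is odd, then $w_l\leq r/\Lambda$, so $|8|w_l^2\leq1$. If $\ord l=i\geq1$, then
\begin{align*}
w_l^2\leq N_i^2\Lambda^{-2^i}\leq\max_{1\leq h\leq i}\rho_{h-1}^4\Lambda^{-2^h}=\max_{1\leq h\leq i}\rho_{h-1}^2\rho_h.
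\end{align*}
For $h\geq2$ we have $|8|\rho_{h-1}^2\rho_h\leq\eta^3<1$. For $h=1$ we have $\rho_0^2\rho_1=\Lambda^2\rho_1^2$, and it remains to see that $|8|\rho_1^2\leq\sigma$. If $p=2$, this follows from $\rho_1<2$. If $p$ is odd, then $r<\Lambda$, so $\rho_1<\Lambda^{-1}$.
\end{proof}

Choose $\kappa\in p^{\Q}$ with $\max(\sigma,\eta,(r/r_0)^2)<\kappa^2<1$, and put $\zeta=\kappa\Lambda/|2|$. Let $\cA$ be the Tate algebra over $\C_p$ of the closed polydisc
\begin{align*}
|s|\leq r,\qquad|z_n|\leq\zeta\quad(n\in\Z/k\Z),
\end{align*}
with its Gauss norm. For the moment the $z_n$ are independent variables, and we ignore \eqref{eq:zero}. Let $\cX$ be the set of families $U=(\mu_n,\nu_n,a_{n,j})$ of elements of $\cA$, where $n\in\Z/k\Z$ and $|j|\geq2$, such that
\begin{align*}
\norm{\mu_n-\tau_n}\leq\kappa\Lambda,\qquad\norm{\nu_n-\tau_n}\leq\kappa\Lambda,\qquad a_{n,j}\in s\cA,\qquad\norm{a_{n,j}}\leq w_j.
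\end{align*}
The coefficients with $|j|\leq1$ are defined by \eqref{eq:central}. Thus $\mu_n$ and $\nu_n$ are units of norm $\Lambda$, and $b_n/s$ is a unit of norm one. For $U,U'\in\cX$ put
\begin{align*}
d_1&=\Lambda^{-1}\max_n\max\left(\norm{\mu_n-\mu_n'},\norm{\nu_n-\nu_n'}\right),\\
d_j&=w_j^{-1}\max_{n,\pm}\norm{a_{n,\pm j}-a'_{n,\pm j}}\quad(j\geq2).
\end{align*}
Then $d=\sup_{j\geq1}d_j$ is a complete ultrametric on $\cX$. Let $\cT(U)$ be the family given by the right sides of \eqref{eq:system}.

\begin{lem}\label{lem:contraction}
The map $\cT$ sends $\cX$ into itself, it is $1$-Lipschitz, and one of its iterates is $\kappa$-Lipschitz. Hence it has a unique fixed point. The same is true with $\cA$ replaced by $\C_p$, when $s$ and $z_n$ are given numbers with $|s|=r$ and $|z_n|\leq\zeta$. Of the coefficients $\tau_n$ and $\delta$, only $|\tau_n|=\Lambda$ and $\delta=\pm1$ are used.
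\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:contraction}]
The series $Q_{n,j}$ converge because $w_l\to0$, and they lie in $s\cA$ when $j\neq0$. Expand the right sides of \eqref{eq:system}, grouping $a_{n,l}a_{n,l'}$ with $a_{n,l'}a_{n,l}$. By the \textit{size} of a resulting term we mean its norm divided by $\Lambda$ if $|j|=1$, and divided by $w_j$ if $|j|\geq2$. Apart from $\tau_n$ in the first two lines, there are four kinds of terms:
\begin{enumerate}[(a)]
\item the terms that do not come from $Q_{n,j}$, of size at most $\Lambda^{-1}$;
\item the term coming from $2z_na_{n,j}$, of size at most $\norm{2z_n}\Lambda^{-|j|}\leq\kappa\Lambda^{1-|j|}$;
\item the terms coming from $2a_{n,l}a_{n,l'}$ with $l\neq l'$ both nonzero, of size at most $|2|\Gamma(l,l')\leq\max(\eta,\Lambda^{-1})$;
\item for even $j$, the term coming from $a_{n,j/2}^2$, of size at most $\Gamma(j/2,j/2)\leq1$.
\end{enumerate}
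The bounds in (a)--(c) are at most $\kappa$, so $\cT(\cX)\subset\cX$.

When $U$ is replaced by $U'$, each integer power of $\mu_n$, $\nu_n$ or $b_n/s$ changes by at most $d_1$ times its norm. So each term of type (a)--(c) changes by an amount of size at most $\kappa d$. A term of type (d) changes by an amount of size at most $\Gamma(j/2,j/2)\max(d_1,d_{|j|/2})$. Write $d_j^+$ for the distances between $\cT(U)$ and $\cT(U')$. We obtain
\begin{align*}
d_j^+\leq\kappa d\quad(j\text{ odd}),\qquad d_{2l}^+\leq\max\big(\kappa d,\;\Gamma(l,l)\max(d_1,d_l)\big).
\end{align*}
In particular $\cT$ is $1$-Lipschitz. By Lemma \ref{lem:weights}-\textit{iii} there is $j_0$ such that $d_j^+\leq\kappa d$ for all $j\geq j_0$. By induction, after $m\geq1$ iterations the $j$-th distance is at most $\kappa d$ whenever $j<2^m$ or $j\geq j_0$. So $\cT^m$ is $\kappa$-Lipschitz once $2^m\geq j_0$. The proof over $\C_p$ is the same.
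\end{proof}

We now impose \eqref{eq:zero}. For $p=2$ its solutions $z_n$ need not be single-valued functions of $s$ on the disc $|s|\leq r$. Nevertheless, the identities \eqref{eq:product} reach the boundary of that disc.

\begin{prop}\label{prop:boundary}
There are $s,z_n\in\C_p$, with $|s|=r$ and $|z_n|\leq\zeta$, such that the corresponding fixed point of $\cT$ over $\C_p$ satisfies \eqref{eq:zero} and \eqref{eq:product}. Moreover,
\begin{align}\label{eq:b}
\nu_nb_n=\delta\mu_{n-1}b_{n-1}\qquad\text{for all }n\in\Z/k\Z.
\end{align}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
Let $U$ be the fixed point over $\cA$, and let $F_n\in\cA$ be the expressions in \eqref{eq:zero}. Let $\cA_0\subset\cA$ be the Tate algebra of the disc $|s|\leq r$.

We first show that $\cA/(F_0,\dots,F_{k-1})$ is a finite $\cA_0$-module. By Lemma \ref{lem:weights}-\textit{iv},
\begin{align}\label{eq:sum}
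\Big\Vert2\sum_{l\geq1}a_{n,l}a_{n,-l}\Big\Vert\leq\max\big(\sigma,(r/r_0)^2\big)\frac{\Lambda^2}{|4|}<\zeta^2.
\end{align}
If $p=2$, then $\zeta>\Lambda$; put $e=2$ and $F_n^*=F_n$. If $p$ is odd, then $\zeta<\Lambda$; put $e=1$ and $F_n^*=F_n/\tau_n$. In both cases $\norm{F_n^*-z_n^e}<\zeta^e$. Any $g\in\cA$ can be written as $g_0+\sum h_nz_n^e$, where $g_0$ is a polynomial over $\cA_0$ of degree less than $e$ in each $z_n$, and every summand has norm at most $\norm{g}$. Replacing $z_n^e$ by $F_n^*$ leaves a remainder that is smaller than $g$ by a fixed factor. By iteration, the monomials of degree less than $e$ in each $z_n$ generate the quotient.

Next let $\pi:\cA\to\C_p[[s]]$ be the substitution $z_n\mapsto\widetilde z_n(s)$. It is a well-defined homomorphism, since $\widetilde z_n(0)=0$, and each coefficient of $\pi(g)$ depends continuously on $g$. So $\pi(U)$ solves \eqref{eq:central} and \eqref{eq:system}, with the sums converging coefficientwise. We claim that $\pi(U)$ is the solution from Lemma \ref{lem:formal}. Omitting $\pi$ from the notation, we prove by induction on $N$ that
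\begin{align*}
\mu_n\equiv\widetilde\mu_n,\quad\nu_n\equiv\widetilde\nu_n\pmod{s^N},\qquad a_{n,j}\equiv\widetilde a_{n,j}\pmod{s^{N+1}}\quad\text{for all }n,j.
\end{align*}
This holds for $N=0$, since all the $a$'s are divisible by $s$. Assume it for $N$. The $Q_{n,j}$ of the two solutions are divisible by $s^2$ and agree modulo $s^{N+2}$. Hence $Q_{n,1}/s$ and $Q_{n,-1}/b_n$ agree with their counterparts modulo $s^{N+1}$. The first line of \eqref{eq:system} gives
\begin{align*}
\mu_n-\widetilde\mu_n\equiv\frac{\delta}{\mu_{n-1}\widetilde\mu_{n-1}}\,(\mu_{n-1}-\widetilde\mu_{n-1})\pmod{s^{N+1}}.
\end{align*}
The constant term of the fraction has absolute value $\Lambda^{-2}$. Going once around the cycle, we get $\mu_n\equiv\widetilde\mu_n$ modulo $s^{N+1}$. The same holds for $\nu_n$, and so $b_n\equiv\widetilde b_n$ modulo $s^{N+2}$. Finally fix $j$ with $|j|\geq2$, and let $\Delta_n$ be the coefficient of $s^{N+1}$ in $a_{n,j}-\widetilde a_{n,j}$. The last two lines of \eqref{eq:system} give $\max|\Delta_n|\leq\Lambda^{-1}\max|\Delta_n|$, so all $\Delta_n$ vanish. The claim follows.

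Therefore $\ker\pi$ contains the $F_n$, as well as $\prod\mu_n-\lambda$ and $\prod\nu_n-\lambda$. It meets $\cA_0$ only in zero. So $\cA_0\subset\cA/\ker\pi$ is a finite ring extension. Take any $s_0$ with $|s_0|=r$. By the lying-over theorem, some maximal ideal of $\cA$ contains both $\ker\pi$ and $s-s_0$. Since $\C_p$ is algebraically closed, every maximal ideal of $\cA$ is the kernel of evaluation at a point of the polydisc \cite[\S7.1.1]{BGR}. Evaluating $U$ at this point gives the required solution. Relation \eqref{eq:b} holds for $n\neq0$ by \eqref{eq:central}, and then for $n=0$ by \eqref{eq:product} and $\delta^k=1$.
\end{proof}

\subsubsection{Passage to the limit}

Take a sequence of radii $r\in p^{\Q}$ increasing to $R$, and for each of them a solution given by Proposition \ref{prop:boundary}. All the unknowns are now sequences in $\C_p$. Fix a nonprincipal ultrafilter on the index set, and write $\lim$ for limits along it. Call a bounded sequence $x$ \textit{negligible} if $\lim|x|<1$. Let $\E$ be the ring of bounded sequences with $\lim|x|\leq1$, modulo the negligible ones.

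The ring $\E$ is a field of characteristic $p$. The constant sequences give a subfield $\F$, which is the residue field of $\C_p$ and so is algebraic over $\F_p$. We shall use the following criterion:
\begin{align}\label{eq:transc}
\begin{gathered}
\text{if $|x|<1$ at every index and $\lim|x|=1$,}\\
\text{then the class of $x$ is transcendental over $\F$.}
\end{gathered}
\end{align}
Indeed, this class is nonzero, and it is not a root of unity, since $|x^N-1|=1$ for all $N\geq1$.

Let $m_n$ and $m_n'$ be the classes of $\mu_n/\tau_0$ and $\nu_n/\tau_0$ in $\E$. They are nonzero. Since $\lambda/\tau_0^k$ does not depend on $r$, \eqref{eq:product} gives
\begin{align}\label{eq:const}
\prod_{n\in\Z/k\Z}m_n\in\F^*.
\end{align}
We contradict \eqref{eq:const} in two cases, according to which of the radii $r_i$ is the smallest.

\subsubsection{The case $\Lambda\geq|4|^{-1}$}

This case includes all odd primes. We have $r_1/r_0=|2|\Lambda^{1/2}\geq1$, and $r_{i+1}>r_i$ for $i\geq1$. So $R=r_0$, and the numbers $|2|\rho_i$ with $i\geq2$ are bounded by a constant $\theta<1$ that does not depend on $r$. We take $\theta\geq\sigma$. Define elements of $\E$ by
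\begin{align*}
u_n=\frac{\tau_n+2z_n}{\tau_0},\qquad I_n=\frac{8sb_n}{\tau_0^2},\qquad\gamma=\frac1{4\tau_0}.
\end{align*}
The sequence defining $I_n$ has absolute value $(r/R)^2$, so $I_n\neq0$. Also $\gamma\in\F$, and $\gamma=0$ unless $p=2$ and $\Lambda=4$.

\begin{claim}\label{claim:reduced}
For all $n\in\Z/k\Z$, the following hold in $\E$:
\begin{align*}
u_n^2&=1-I_n,&m_n'I_n&=\delta m_{n-1}I_{n-1},\\
m_n&=u_n+\gamma I_n/m_{n-1}^2,&m_n'&=u_n+\delta\gamma I_n/(m'_{n+1})^2.
\end{align*}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:reduced}]
Multiply \eqref{eq:zero} by $4/\tau_0^2$. The terms with $z_{n\pm1}$ become negligible. So does the sum over $l\geq2$, by Lemma \ref{lem:weights}-\textit{iv}. Since $\tau_n^2/\tau_0^2-1$ is negligible by Lemma \ref{lem:cycle}, we obtain the first identity. The second is \eqref{eq:b}.

Consider \eqref{eq:system} with $j=\pm2$. If $l+l'=\pm2$ and $\ord l<\ord l'$, then $\ord l'\geq2$. So, by Lemma \ref{lem:weights}, all terms of types (a)--(c) have size at most $\theta$. Up to errors of absolute value at most $\theta w_2$, we get
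\begin{align*}
a_{n,2}=s^2/\mu_{n-1}^2,\qquad a_{n,-2}=\delta b_{n+1}^2/\mu_n^2=\delta b_n^2/\nu_{n+1}^2.
\end{align*}
For $j=\pm1$, Lemma \ref{lem:weights}-\textit{i} shows that every term of type (c) has size at most $\theta$, except possibly the one with $(l,l')=(\mp1,\pm2)$. So, up to errors of absolute value at most $\theta\Lambda$,
\begin{align*}
\mu_n=\tau_n+2z_n+2b_na_{n,2}/s,\qquad\nu_n=\tau_n+2z_n+2sa_{n,-2}/b_n.
\end{align*}
Since $|2|w_2=|2|\rho_1\Lambda\leq\Lambda$, we may substitute the approximations for $a_{n,\pm2}$. Division by $\tau_0$ gives the last two identities.
\end{proof}

If $C\in\E$ is transcendental over $\F$, then the degree of rational functions in $C$ is the negative of a valuation on $\F(C)$. A real valuation extends to any field extension. So there is a homomorphism $\deg:\E^*\to\R$ such that
\begin{align*}
\deg(x+y)\leq\max(\deg x,\deg y),\qquad\deg C=1,\qquad\deg|_{\F^*}=0,
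\end{align*}
where we set $\deg0=-\infty$. Put $W_n=u_nI_n=u_n-u_n^3$.

Suppose first that $\gamma=0$. Then $m_n=m_n'=u_n$ and $W_n=\delta W_{n-1}$. The element $C=W_0=m_0I_0$ is transcendental by \eqref{eq:transc}. From $m_n-m_n^3=\pm C$ we get $\deg m_n=1/3$ for every $n$. This contradicts \eqref{eq:const}.

Suppose now that $\gamma\neq0$. Then $p=2$, so $\delta=1$ in $\E$. Put
\begin{align*}
G_n=m_nI_n=m'_{n+1}I_{n+1},\qquad H_n=I_{n+1}/m_n=I_n/m'_{n+1}.
\end{align*}
By Claim \ref{claim:reduced}, $G_n=W_n+\gamma H_{n-1}^2$ and $G_{n-1}=W_n+\gamma H_n^2$. It follows that $C=G_n+\gamma H_n^2$ does not depend on $n$, and that
\begin{align}\label{eq:GH}
G_n=C-\gamma H_n^2,\qquad W_n=G_n+G_{n-1}-C,\qquad G_nH_n=I_nI_{n+1}.
\end{align}
The sequence defining $C$ has absolute value $(r/R)^2$, so $C$ is transcendental by \eqref{eq:transc}. Let $x_n=\deg I_n$. Since $I_n=1-u_n^2$ and $W_n=u_n-u_n^3$,
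\begin{align}\label{eq:xn}
x_n\leq\tfrac23\max(0,\deg W_n),\quad\text{with equality if }\deg W_n>0.
\end{align}
Let $\beta=\max\deg H_n$, and suppose that $\beta>1/2$. By \eqref{eq:GH} and \eqref{eq:xn}, all $x_n$ are at most $4\beta/3$. At an index where $\deg H_n=\beta$ we have $\deg G_n=2\beta$, so $3\beta=x_n+x_{n+1}\leq8\beta/3$. This is absurd. Hence $\deg H_n\leq1/2$, $\deg G_n\leq1$ and $x_n\leq2/3$ for all $n$.

The indices are thus of two kinds. If $\deg H_n<1/2$, then $\deg(G_n-C)<1$, and
\begin{align*}
\deg(G_n/H_n)=(1-x_n)+(1-x_{n+1}).
\end{align*}
If $\deg H_n=1/2$, then $\deg G_n\leq\frac43-\frac12<1$, and
\begin{align*}
\deg(G_n/H_n)=\left(x_n-\tfrac12\right)+\left(x_{n+1}-\tfrac12\right).
\end{align*}
Sum these formulas over $n$, and collect the two brackets that contain a given $x_n$. If $n-1$ and $n$ are of different kinds, the two brackets add up to $1/2$. If they are of the same kind, then $\deg W_n=1$ by \eqref{eq:GH}, so $x_n=2/3$, and the brackets add up to $2/3$ or $1/3$. Therefore $\deg\prod(G_n/H_n)>0$. But $\prod(G_n/H_n)=\prod m_n^2$, and this contradicts \eqref{eq:const}.

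\subsubsection{The case $p=2$ and $1<\Lambda<4$}

Now $r_1<r_0$. Let $q\geq1$ be the smallest index with $r_q=R$. It grows without bound as $\Lambda\to1$, so we no longer write out the equations in $\E$. We show instead that all the $m_n$ are equal and transcendental. Put
\begin{align*}
h=2^q,\qquad\epsilon=|2|\rho_q=(r/R)^h,\qquad\theta=\max\Big(\sigma^{1/2},\;\max_{0\leq i<q}R/r_i\Big).
\end{align*}
Then $\theta<1$ does not depend on $r$, while $\epsilon\to1$. We have
\begin{align}\label{eq:levels}
|2|\rho_i\leq\theta\quad(1\leq i<q),\qquad|2|\rho_i\leq\epsilon^2\quad(i>q).
\end{align}
Apply \eqref{eq:zero} and \eqref{eq:sum} at an index where $|z_n|$ is largest. This gives $|z_n|^2\leq\max(\Lambda|z_n|,4\theta^2\Lambda^2)$. Since $\theta>1/2$, we obtain
\begin{align}\label{eq:z}
|2z_n|\leq\theta\Lambda\qquad\text{for all }n.
\end{align}
So all terms of types (a) and (b) have size at most $\theta$.

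After dropping finitely many radii we may assume that $\theta<\epsilon^3$. Then $\eta=\epsilon$. If $q\geq2$, then $\rho_q>\rho_{q-1}$ by \eqref{eq:levels}. Since $\rho_{i+1}/\rho_i=(r\Lambda^{-i-5/2})^{2^i}$, this forces $\rho_0<\rho_1<\dots<\rho_q$. Hence, for every value of $q$,
\begin{align}\label{eq:exact}
N_i=\rho_{i-1}^2=\Lambda^{2^i}\rho_i\qquad(1\leq i\leq q).
\end{align}

\begin{claim}\label{claim:size}
For all $n$, $|\mu_n/\tau_n-1|$ equals $\epsilon$ if $q=1$, and equals $\epsilon^2$ if $q\geq2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:size}]
Write $\alpha_{n,l}=|a_{n,l}|/w_l\leq1$. A term of type (c) has size exactly $|2|\Gamma(l,l')\alpha_{n,l}\alpha_{n,l'}$, and similarly for type (d).

First, $\alpha_{n,\pm2^i}=1$ for all $n$ and all $0\leq i\leq q$. This is clear for $i=0$. For $1\leq i\leq q$, we have $\Gamma(2^{i-1},2^{i-1})=1$ by \eqref{eq:exact} and $N_0=\Lambda\rho_0$. So, by induction, the term of type (d) in the equation with $j=\pm2^i$ has size one, while all other terms have size at most $\kappa<1$.

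Second, $\alpha_{n,j}\leq\epsilon$ for odd $j$ with $|j|\geq3$. Indeed, these equations contain no term of type (d), and every other term has size at most $\max(\theta,\eta)=\epsilon$.

Third, if $q\geq2$, then $\alpha_{n,1-h}=\epsilon$. To see this, list the terms of type (c) in the equation with $j=1-h$ by their odd index $l$. For $l=1$ we have $l'=-h$, and the size is exactly $|2|N_q\Lambda^{-h}=\epsilon$. For $l=-1$ we have $\ord l'=1<q$, and the size is at most $\theta$. For $|l|\geq3$ the size is at most $\epsilon\,\alpha_{n,l}\leq\epsilon^2$. So the term with $l=1$ dominates.

Finally, consider the equation with $j=1$. By Lemma \ref{lem:weights}-\textit{i} and \eqref{eq:levels}, a term of type (c) has size at most $\theta$ unless $(l,l')=(1-2^i,2^i)$ with $i\geq q$. For $i>q$ the size is at most $\epsilon^2\alpha_{n,l}\leq\epsilon^3$. For $i=q$ it is exactly $\epsilon\,\alpha_{n,1-h}$, which is $\epsilon$ if $q=1$ and $\epsilon^2$ if $q\geq2$. This term dominates all the others.
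\end{proof}

\begin{claim}\label{claim:equal}
For all $n$, $|\mu_n-\mu_0|\leq\theta\Lambda$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:equal}]
We work in $\cX$ over $\C_p$, with the given value of $s$. Let $\cT'$ be the map obtained from $\cT$ by replacing every $\tau_n$ by $\tau_0$, every $z_n$ by $0$, and $\delta$ by $1$, in both \eqref{eq:central} and \eqref{eq:system}. By Lemma \ref{lem:cycle},
\begin{align*}
|\tau_n-\tau_0|\leq2^{-1/2}\Lambda\leq\min(\kappa,\theta)\Lambda.
\end{align*}
So this replacement does not change the set $\cX$, and Lemma \ref{lem:contraction} applies to $\cT'$. We also have $|\delta-1|\leq1/2<\theta$ and \eqref{eq:z}. Comparing the two maps term by term, we find that $d(\cT(V),\cT'(V))\leq\theta$ for all $V\in\cX$. Both maps are $1$-Lipschitz and $d$ is an ultrametric, so the same bound holds for $\cT^m$ and $(\cT')^m$, for every $m$.

Let $U$ and $U'$ be the two fixed points, and choose $m$ such that $\cT^m$ is $\kappa$-Lipschitz. Then $d(U,U')\leq\max(\kappa\,d(U,U'),\theta)$, and therefore $d(U,U')\leq\theta$.

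Now consider the families in $\cX$ for which all $\mu_n$ and $\nu_n$ are equal to one number and $a_{n,j}$ depends only on $|j|$. They form a nonempty closed set. For such a family, \eqref{eq:central} with $\delta=1$ gives $b_n=s$, and \eqref{eq:system} shows that $\cT'$ preserves this set. So $U'$ belongs to it. Each $\mu_n$ thus lies within $\theta\Lambda$ of one and the same number.
\end{proof}

By Claim \ref{claim:size} and \eqref{eq:transc}, $m_0-1$ is transcendental over $\F$. By Claim \ref{claim:equal}, $m_n=m_0$ for all $n$. So $\prod m_n=m_0^k$ is transcendental over $\F$, contrary to \eqref{eq:const}. Both cases are now excluded, and Theorem \ref{thm:padic} is proved. \qed

\subsection{Proof of Theorem \ref{thm:dyn}}

\subsubsection{Proof of i}

We use the standard averaging argument (see \cite{BS}). A periodic point $P$ belongs to $K^+\cap K^-$. Suppose that it lies in the interior of $K^+$. The iterates $f^{kn}$, $n\geq0$, are then uniformly bounded near $P$ \cite{FM}. So $L=Df^k(P)$ has bounded positive powers. Since $\det L=1$, its negative powers are bounded too. A subsequence of the maps
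\begin{align*}
\frac1N\sum_{n=0}^{N-1}L^{-n}\circ(f^{kn}-P)
\end{align*}
converges near $P$ to a holomorphic map $\Phi$ with $\Phi(P)=0$, $D\Phi(P)=\mathrm{Id}$ and $\Phi\circ f^k=L\circ\Phi$. This contradicts Theorem \ref{thm:main}. Hence $P\in\partial K^+$. The same argument for $f^{-1}$ gives $P\in\partial K^-$.

\subsubsection{Proof of ii}

If all the $\omega_j$ vanished, the Birkhoff normalization would be a formal linearization, contrary to Theorem \ref{thm:main}. So some $\omega_j$ is nonzero. For a real-analytic area-preserving germ at an irrationally elliptic fixed point, a nonzero twist coefficient of any order implies that every neighborhood contains other periodic points (Birkhoff's fixed point theorem, \cite[\S24]{SM}) and invariant closed curves around the fixed point (Moser's theorem, \cite[\S34]{SM}). \qed

\section{Concluding remarks and open problems}\label{sec:conclusion}

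When $4c$ is an algebraic integer, Lemma \ref{lem:cycle} shows that there is no saddle at any prime. The system \eqref{eq:system} then has small divisors, and our method does not apply. We nevertheless expect the hypothesis on $c$ to be unnecessary.

\begin{conj}\label{conj:all}
For every $c\in\C$ and $\delta=\pm1$, no periodic point of $f_{c,\delta}$ is formally linearizable.
\end{conj}

Theorem \ref{thm:main} reduces this conjecture to a statement without small divisors: any counterexample is Galois conjugate to one at a complex saddle. Indeed, let $P$ be formally linearizable, with multipliers $\lambda^{\pm1}$. If $\lambda$ were a root of unity, some iterate of $f$ would have a formal curve of fixed points. This is impossible, because each iterate has only finitely many fixed points \cite{FM}. By Theorem \ref{thm:main}, $\lambda$ is an algebraic integer. Kronecker's theorem then gives a conjugate of $\lambda$ of modulus greater than one, and a suitable automorphism of $\C$ carries $P$ to a formally linearizable saddle of another map in the family. Integrality is essential in this argument. It rules out multipliers such as $(3+4i)/5$, all of whose conjugates lie on the unit circle.

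It is natural to ask for the same integrality in higher degree.

\begin{conj}
Let $f$ be a polynomial automorphism of $\C^2$ with positive entropy and Jacobian one. Then the multipliers of any formally linearizable periodic point of $f$ are algebraic units.
\end{conj}

Our proof uses a feature of degree two: a $p$-adic cycle is either strongly hyperbolic at each of its points or at none of them. In higher degree both behaviors can occur along one cycle.

Finally, a negative answer to Bedford's question would also require excluding rotation domains that contain no periodic point. Such a domain does not come with a formal expansion over $\overline{\Q(c)}$, and we do not know an arithmetic approach to it.

\begin{thebibliography}{99}

\bibitem{ADP}
K.~Allen, D.~DeMark and C.~Petsche.
Non-Archimedean H\'enon maps, attractors, and horseshoes.
\textit{Res. Number Theory} 4 (2018), Art.~5.

\bibitem{AA}
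S.~Aubry and G.~Abramovici.
Chaotic trajectories in the standard map. The concept of anti-integrability.
\textit{Phys. D} 43 (1990), 199--219.

\bibitem{Bedford}
E.~Bedford.
Dynamics of polynomial diffeomorphisms of $\C^2$: foliations and laminations.
arXiv:1501.01402.

\bibitem{Bedford-survey}
E.~Bedford.
Fatou components for conservative holomorphic surface automorphisms.
In \textit{Geometric Complex Analysis}, Springer, 2018.

\bibitem{BS}
E.~Bedford and J.~Smillie.
Polynomial diffeomorphisms of $\C^2$. II. Stable manifolds and recurrence.
\textit{J. Amer. Math. Soc.} 4 (1991), 657--679.

\bibitem{BGR}
S.~Bosch, U.~G\"untzer and R.~Remmert.
\textit{Non-Archimedean Analysis}.
Springer, 1984.

\bibitem{DGG}
A.~Delshams, M.~Gonchenko and S.~V.~Gonchenko.
On bifurcations of area-preserving and non-orientable maps with quadratic homoclinic tangencies.
arXiv:1410.5704.

\bibitem{DMS}
H.~R.~Dullin, J.~D.~Meiss and D.~Sterling.
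Generic twistless bifurcations.
\textit{Nonlinearity} 13 (2000), 203--224.

\bibitem{Epstein}
A.~Epstein.
Integrality and rigidity for postcritically finite polynomials.
\textit{Bull. Lond. Math. Soc.} 44 (2012), 39--46.

\bibitem{FM}
S.~Friedland and J.~Milnor.
Dynamical properties of plane polynomial automorphisms.
\textit{Ergodic Theory Dynam. Systems} 9 (1989), 67--99.

\bibitem{Henon}
M.~H\'enon.
Numerical study of quadratic area-preserving mappings.
\textit{Quart. Appl. Math.} 27 (1969), 291--312.

\bibitem{Ingram}
P.~Ingram.
Canonical heights for H\'enon maps.
\textit{Proc. Lond. Math. Soc.} 108 (2014), 780--808.

\bibitem{Krikorian}
R.~Krikorian.
Existence of exotic rotation domains and Herman rings for quadratic H\'enon maps.
arXiv:2511.01044.

\bibitem{Moser56}
J.~Moser.
The analytic invariants of an area-preserving mapping near a hyperbolic fixed point.
\textit{Comm. Pure Appl. Math.} 9 (1956), 673--692.

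\bibitem{Moser94}
J.~Moser.
On quadratic symplectic mappings.
\textit{Math. Z.} 216 (1994), 417--430.

\bibitem{SM}
C.~L.~Siegel and J.~K.~Moser.
\textit{Lectures on Celestial Mechanics}.
Springer, 1971.

\end{thebibliography}

\end{document}
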